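\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divi}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[K-semistable surfaces without polystable degenerations]{K-semistable surfaces without \\ K-polystable degenerations}
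\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We study whether a K-semistable polarized manifold degenerates to a K-polystable variety. This is predicted by geometric invariant theory, and it holds for Fano varieties by a theorem of Li, Wang and Xu. We show that it fails for general polarizations, already in dimension $2$. We construct a smooth polarized rational surface with finite automorphism group which is K-semistable, while no test configuration for it has a K-polystable variety as its central fibre, even a reducible or non-normal one. The proof is algebraic and rests on a lower bound for Donaldson--Futaki invariants in terms of Zariski decompositions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

K-stability was introduced by Tian \cite{T} and Donaldson \cite{D02} in connection with K\"ahler metrics of constant scalar curvature. It is modelled on geometric invariant theory, where every semistable point is carried to a polystable point by a one-parameter subgroup. This basic fact is the reason that polystable objects represent the points of a moduli space, and its analogue is part of the picture behind the K-moduli conjecture (see e.g. \cite{O13}).

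For Fano varieties with the anticanonical polarization, the analogue is a theorem of Li, Wang and Xu \cite{LWX}: a K-semistable one has a test configuration with K-polystable central fibre, and this fibre is unique. For general polarizations, Chen and Sun \cite{CS} proved the uniqueness of a smooth degeneration with constant scalar curvature, when there is one.

In general one has to allow singular limits. Indeed the strictly semistable examples arising from ruled manifolds \cite{ACGT} are expected to break into several pieces, as in Donaldson's picture for toric varieties \cite{D02}. On the other hand, trouble is known to occur if one starts from a variety or a pair that is not log terminal. A nodal cubic is K-semistable by \cite{O12}, and it degenerates to ever longer cycles of rational curves. Similar behavior appears for the parallelograms in the decomposition of semistable toric pairs \cite{D02}, \cite{Sz}, and for log Calabi--Yau pairs \cite{A+}. Thus the existence problem takes the following form.

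\begin{question}\label{question}
Let $(X,L)$ be a smooth K-semistable polarized variety. Does it have a test configuration whose central fibre is a K-polystable variety, possibly singular and reducible?
\end{question}

The answer is positive for curves. As far as we know, the question has been open in every higher dimension. In this paper, we answer it negatively.

\begin{theorem}[see Theorem~\ref{main} for a more precise statement]\label{intro1}
There exist a blow-up $X$ of $\PP^2$ at $46$ points, some of them infinitely near, and an ample line bundle $L$ on $X$ such that

(1) $(X,L)$ is K-semistable and $\Aut(X,L)$ is finite, and

(2) no test configuration for $(X,L)$, of any exponent, has a K-polystable variety as its central fibre.
\end{theorem}

It follows that no K-polystable variety with reductive automorphism group is a limit of $(X,L)$ in any isotrivial family, or in any finite chain of such families (Corollary~\ref{reductive}).

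The surface contains a distinguished smooth rational curve $D$. For $c>0$, let $\GG_c$ be the filtration of the section ring by the order of vanishing along $D$, truncated at level $c$. In the examples of \cite{ACGT}, the Donaldson--Futaki invariant of the corresponding test configuration is a nonzero polynomial in $c$, so that it has finitely many zeros. In our case it is only piecewise polynomial, because other curves enter the base locus as $c$ grows. We arrange that it is nonnegative and that \emph{one of its pieces vanishes identically}. The main work is then to control all the other test configurations.

\begin{theorem}[= Proposition~\ref{null} and Theorem~\ref{semistable}]\label{intro2}
For every rational $c\in[6,7]$, the filtration $\GG_c$ defines a test configuration with $\DF=0$. Every test configuration for $(X,L)$ has $\DF\ge0$. If equality holds and the central fibre is reduced, then the test configuration is defined by vanishing orders along $D$ alone.
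\end{theorem}

A test configuration uses only finitely many levels in $[6,7]$. Its central fibre can therefore be cut again at a new level, at no cost in the Donaldson--Futaki invariant. This gives Theorem~\ref{intro1}.

The proof of Theorem~\ref{intro2} starts from an integral formula for $\DF$ (Proposition~\ref{formula}). It is a version for surfaces of formulas due to Ross--Thomas \cite{RT}, Fujita \cite{Fu}, Dervan--Legendre \cite{DL} and Boucksom--Jonsson \cite{BJ}, and we include a direct proof. Our polarization is close to one pulled back from a log canonical surface with numerically trivial canonical class. Polarizations close to a contraction were used by Panov and Ross \cite{PR} to produce instability. Here the separation of scales serves to prove semistability.

The paper is arranged as follows. Section 2 recalls test configurations and proves the integral formula. Section 3 constructs $(X,L)$ and the filtrations $\GG_c$. Section 4 proves K-semistability and treats the case of equality. Section 5 shows that there is no polystable degeneration.

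\section{Test configurations and Zariski decompositions}

We refer to \cite{BHJ} for test configurations, to \cite{KM} for singularities of pairs and to \cite{La} for positivity. We work over $\CC$. A \emph{polarized variety} is a reduced, connected, equidimensional projective scheme with an ample $\QQ$-line bundle.

\subsection{Filtrations and K-stability}

Let $(X,L)$ be a polarized variety. Put $R_k=H^0(X,kL)$, where $k\ge0$ always runs over the multiples of a sufficiently divisible integer. Test configurations for $(X,L)$, which we take to be ample, correspond to decreasing multiplicative $\ZZ$-filtrations $\FF$ of $\bigoplus R_k$ whose Rees algebra $\bigoplus_{k,a}\FF^aR_k$ is finitely generated \cite[\S2]{BHJ}. The central fibre is $\Proj\bigoplus_{k,a}\gr^a_\FF R_k$. With $w_k=\sum_a a\dim\gr_\FF^aR_k$, the Donaldson--Futaki invariant is defined by
\begin{equation}\label{defDF}
\frac{w_k}{k\dim R_k}=\mathrm{const}-\frac{\DF(\FF)}{2k}+o(k^{-1}).
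\end{equation}

\begin{definition}\label{defK}
We say that $(X,L)$ is \textbf{K-semistable} if $\DF\ge0$ for all test configurations. It is \textbf{K-polystable} if moreover every test configuration with reduced central fibre and $\DF=0$ becomes a product configuration after normalization.
\end{definition}

Several conventions for polystability of non-normal varieties are in use. We have chosen a weak one, which makes Theorem~\ref{intro1} stronger.

Now let $X$ be smooth. We call a finitely generated filtration \emph{integral divisorial} if it is of the form
\begin{equation}\label{divisorial}
\FF^aR_k=\{s\in R_k : v_i(s)+kc_i\ge a\ \text{ for all } i\}
\end{equation}
for finitely many $c_i\in\QQ$ and valuations $v_i$, each of which is either trivial or equal to $b_i\ord_{C_i}$, with $b_i\in\ZZ_{>0}$ and $C_i$ a prime divisor over $X$. We use \eqref{divisorial} for real $a$ as well. We need two standard facts, for which see \cite[\S\S2--5 and \S7]{BHJ} and also \cite{LX}.

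\begin{proposition}\label{standard}
Let $(X,L)$ be a smooth polarized variety.

(1) A test configuration with reduced central fibre is normal, and its filtration is integral divisorial.

(2) For any test configuration $\FF$, the normalized base change $\FF_d$ of sufficiently divisible degree $d$ has reduced central fibre and satisfies $\DF(\FF_d)\le d\cdot\DF(\FF)$.
\end{proposition}

\subsection{The nef divisors attached to a filtration}\label{nefpart}

Let $X$ be a smooth surface and $\FF$ an integral divisorial filtration. Let $\tau$ be the maximum of $a/k$ over all $k>0$ and $a$ with $\FF^aR_k\ne0$. By finite generation, it exists and is rational. Choose a birational morphism $\pi:Y\to X$ from a smooth projective surface on which all the $C_i$ appear. For $t\le\tau$, let $N^0_t$ be the smallest effective $\RR$-divisor on $Y$ whose coefficient along $C_i$ is at least $(t-c_i)/b_i$ for every nontrivial $v_i$. Then
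$$\FF^{kt}R_k=\{s : \pi^*\divi(s)\ge kN_t^0\}.$$
The divisor $N^0_t$ is convex in $t$ and vanishes for $t\ll0$. Since $\pi^*L-N^0_\tau$ is $\QQ$-effective, $\pi^*L-N^0_t$ is big for $t<\tau$. Write its Zariski decomposition as $P_t+N^1_t$, and put
$$N_t=N^0_t+N^1_t=\pi^*L-P_t,\qquad \Gamma_t=\text{the reduced support of }N_t.$$

\begin{lemma}\label{zariski}
The divisors $N_t$ are supported on a fixed finite set of curves. Their coefficients are nondecreasing, convex, rational piecewise affine functions of $t$ with finitely many pieces, hence extend continuously to $t=\tau$. For $t\le\tau$ we have
\begin{equation}\label{sections}
\FF^{kt}R_k=\{s : \pi^*\divi(s)\ge kN_t\}.
\end{equation}
The function $\rho(t):=(P_t^2/L^2)^{1/2}$ is nonincreasing and concave.
\end{lemma}

\begin{proof}
Suppose that $N\ge N_t^0$ and that $\pi^*L-N$ has nonnegative degree on each component of $N^1_t$. We claim that $N\ge N_t$. Write $N-N_t=N_+-N_-$ with $N_\pm$ effective and without common components. Then $N_-$ is supported on $N^1_t$, and
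$$0\le (P_t-N_++N_-)\cdot N_-\le N_-^2.$$
So $N_-=0$ by negative definiteness.

The claim gives monotonicity, convexity and \eqref{sections}. The supports $\Gamma_t$ increase with $t$, and $N^1_t$ has fewer components than the Picard number of $Y$. So only a finite set $\mathcal C$ of curves occurs. The pairs $(t,N)$ such that $N\ge N^0_t$, $N$ is supported on $\mathcal C$, and $(\pi^*L-N)\cdot C\ge0$ for all $C\in\mathcal C$ form a rational polyhedron. By the claim, $N_t$ is the least element of its slice at $t$. Thus $N_t$ is rational piecewise affine.

Finally, if $P$ and $P'$ are nef and $P-P'$ is effective, then $P^2\ge P'^2$. Together with the Hodge index theorem, this gives the statement on $\rho$.
\end{proof}

\subsection{A formula for the Donaldson--Futaki invariant}

\begin{proposition}\label{formula}
Let $(X,L)$ be a smooth polarized surface with $K_X\cdot L=0$. For every integral divisorial filtration $\FF$, we have
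$$\DF(\FF)=\frac{2}{L^2}\int_{-\infty}^{\tau}(K_Y+\Gamma_t)\cdot P_t\,dt.$$
\end{proposition}

\begin{proof}
Fix an integer $t_0<\tau$ with $N_{t_0}=0$. The integrand vanishes for $t\le t_0$. We may assume that $k\tau$ and all $kc_i$ are integers. Then
$$w_k=kt_0\dim R_k+\sum_{kt_0<a\le k\tau}\dim\FF^aR_k .$$
For $t=a/k$, put $U=\lceil kN_t\rceil-kN_t$ and $M=kP_t-U$. The divisor $M$ is integral, $U$ stays in a bounded set of divisors supported on $\mathcal C$, and $\FF^aR_k=H^0(Y,M)$.

We first show that the sum over $a$ of $h^1(M)+h^2(M)$ is $o(k^2)$. Choose a smooth curve $W$ such that $W-U-K_Y$ is ample for all possible $U$. By Kodaira vanishing $M+W$ has no higher cohomology. Restricting it to $W$ gives $h^1(M)+h^2(M)=O(k)$, uniformly in $t\in[t_0,\tau]$.

Next fix $t_1<\tau$. Since $P_{t_1}$ is big, there are $k_1>0$ and an effective integral divisor $W'$ such that $k_1P_t-W'-U-K_Y$ is ample for all $U$ and all $t$ near $t_1$. For such $t$ and $k\ge k_1$, the divisor $M-W'$ has no higher cohomology. Hence $h^2(M)=0$ and $h^1(M)=h^1(W',M|_{W'})$. The last number is bounded, since the degrees of $M$ on the components of $W'$ are bounded below. So $h^1(M)+h^2(M)=O(1)$ uniformly on compact subsets of $[t_0,\tau)$. The two estimates give the assertion.

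By Riemann--Roch,
$$\chi(M)=\tfrac12k^2P_t^2-\tfrac12kK_Y\cdot P_t-kU\cdot P_t+O(1).$$
The trapezoidal rule gives
\begin{equation}\label{trapezoid}
\sum_a\tfrac12k^2P_{a/k}^2=\frac{k^3}{2}\int_{t_0}^\tau P_t^2\,dt+\frac{k^2}{4}(P_\tau^2-L^2)+O(k).
\end{equation}
To sum $U\cdot P_t$, consider an open interval on which $N_t$ and $N^0_t$ are affine, and a component $C$ of $\Gamma_t$ with $P_t\cdot C>0$ there. As $C$ does not occur in $N^1_t$, its coefficient in $N_t$ is $(t-c_i)/b_i$ for some $i$. Its coefficient in $U$ is then periodic in $a$, with mean $\frac12(1-1/b_i)$. Writing $\dot N_t$ for the derivative and using $\frac{d}{dt}P_t^2=-2\dot N_t\cdot P_t$, we obtain
\begin{align*}
\sum_akU\cdot P_{a/k}&=\frac{k^2}{2}\int_{t_0}^\tau(\Gamma_t-\dot N_t)\cdot P_t\,dt+O(k)\\
&=\frac{k^2}{2}\int_{t_0}^\tau\Gamma_t\cdot P_t\,dt+\frac{k^2}{4}(P_\tau^2-L^2)+O(k).
\end{align*}
The boundary term cancels the one in \eqref{trapezoid}. Therefore
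$$w_k=kt_0\dim R_k+\frac{k^3}{2}\int_{t_0}^\tau P_t^2\,dt-\frac{k^2}{2}\int_{t_0}^\tau(K_Y+\Gamma_t)\cdot P_t\,dt+o(k^2).$$
Since $\dim R_k=\frac12k^2L^2+O(1)$, the formula follows from \eqref{defDF}.
\end{proof}

\section{A polarized rational surface}

\subsection{The surface}

Take five lines $\ell_0,\ldots,\ell_4\subset\PP^2$, no three of them concurrent. Let $X$ be obtained by blowing up, in this order,

(1) the six points $\ell_i\cap\ell_j$ with $1\le i<j\le4$,

(2) $22$ distinct points of $\ell_0$ which lie on none of the other lines, and

(3) one point on each of $18$ of the exceptional curves from (2), away from the strict transform of $\ell_0$.

Let $D,B_1,\ldots,B_4$ be the strict transforms of $\ell_0,\ell_1,\ldots,\ell_4$. Let $E_1,\ldots,E_{18}$ be the strict transforms of the curves used in (3), and $F_1,\ldots,F_{18}$ the last exceptional curves. We denote this set of $41$ curves by $\TT$. They form a tree with simple normal crossings, and the nonzero intersection numbers among them are
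\begin{gather*}
D^2=-21,\qquad B_i^2=E_j^2=-2,\qquad F_j^2=-1,\\
D\cdot B_i=D\cdot E_j=E_j\cdot F_j=1.
\end{gather*}
Put $B=\sum B_i$, $E=\sum E_j$ and $F=\sum F_j$. The divisor $\ell_0+\frac12(\ell_1+\cdots+\ell_4)$ is anticanonical, and it has multiplicity one at the points in (1) and (2). Hence
\begin{equation}\label{canonical}
K_X\equiv F-D-\tfrac12B.
\end{equation}

The intersection form on $\TT$ is negative definite. Indeed it is so on $\TT\setminus\{D\}$, and the divisor $D+\frac12B+E+F$ is orthogonal to these curves and has square $-1$. In particular, a divisor supported on $\TT$ which has nonpositive degree on every curve of $\TT$ is effective.

The identity component of $\Aut(X)$ descends to $\PP^2$ and preserves $\ell_1,\ldots,\ell_4$, so it is trivial. Thus $\Aut(X,L)$ is finite for every ample $L$.

\subsection{The polarization}

Fix a very ample divisor $H_0$ on $X$. Let $H$ be the $\QQ$-divisor orthogonal to $\TT$ such that $H-H_0$ is supported on $\TT$. Then $H-H_0$ is effective. So $H$ is nef and big, and
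\begin{equation}\label{HH}
H\cdot C\ge H_0\cdot C\qquad\text{for every curve } C\notin\TT.
\end{equation}
For a positive integer $q$ such that $qH$ is integral, we put
\begin{equation}\label{defL}
L=qH-(54D+30B+56E+57F).
\end{equation}
Direct computation and \eqref{canonical} give
\begin{equation}\label{degrees}
L\cdot D=L\cdot B_i=6,\qquad L\cdot E_j=L\cdot F_j=1,\qquad K_X\cdot L=0.
\end{equation}
By \eqref{HH} and the Nakai--Moishezon criterion, $L$ is ample for large $q$. From now on $q$ is sufficiently large. In particular we assume $L^2\ge\frac12q^2H^2$.

\subsection{An interval of test configurations with vanishing invariant}

Write $u_+=\max(u,0)$. For $x\ge0$, put $\theta(x)=\min\{1,\frac12(3-x)_+\}$. Define
$$f(0)=0,\qquad f(x)=18\,\theta(x)-2(6-x)_+\quad(x>0),$$
and $\Phi(x)=\int_0^xf$. On the intervals $(0,1]$, $[1,3]$, $[3,6]$ and $[6,\infty)$, the function $f$ equals $6+2x$, $15-7x$, $2x-12$ and $0$ respectively. Thus $\Phi(1)=7$, the function $\Phi$ is concave on $[1,3]$, and $\Phi(x)=(6-x)^2$ on $[3,6]$. It follows that
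\begin{equation}\label{Phi}
\Phi>0\ \text{ on }(0,6),\qquad \Phi=0\ \text{ on }[6,\infty).
\end{equation}

Put $V_k(u)=\{s\in R_k:\ord_D(s)\ge u\}$. For rational $c>0$, define
$$\GG_c^bR_k=V_k(b)\quad\text{if } b\le ck,\qquad \GG_c^bR_k=0\quad\text{if } b>ck.$$

\begin{proposition}\label{null}
For rational $c\in(0,7]$, the filtration $\GG_c$ is finitely generated, and $\DF(\GG_c)=2\Phi(c)/L^2$. In particular, $\DF(\GG_c)=0$ for $c\in[6,7]$.
\end{proposition}

\begin{proof}
For $0\le x\le7$, put
$$P(x)=L-xD-\frac{(x-6)_+}{2}B-\frac{(x-1)_++(x-3)_+}{2}E-(x-3)_+F.$$
Its degrees on $B_i$, $E_j$ and $F_j$ are $(6-x)_+$, $(1-x)_+$ and $\theta(x)$, and its degree on $D$ is at least $6$. For large $q$ we also have $P(x)^2>0$, and $P(x)\cdot C\ge H_0\cdot C$ for $C\notin\TT$ by \eqref{HH}. So $P(x)$ is nef and big, and it is the positive part of the Zariski decomposition of $L-xD$.

Since $K_X$ has nonpositive degree on $B_i$, $E_j$ and $F_j$, the divisor $mP(x)-K_X$ is nef and big for $m\gg0$. By the basepoint-free theorem, $P(x)$ is semiample for rational $x$.

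Consider the ring $\bigoplus_{0\le b\le7k}V_k(b)$. Over each of the four cones where $b/k$ lies in $[0,1]$, $[1,3]$, $[3,6]$ or $[6,7]$, a Veronese subring of finite index is the bigraded section ring of two semiample divisors. Such a ring is finitely generated \cite[Lemma 2.8]{HK}. A multigraded domain is finitely generated if a Veronese subring of finite index is (see \cite[\S2]{CL}). Hence our ring is finitely generated, and so is the Rees algebra of $\GG_c$.

Thus $\GG_c$ is integral divisorial, with $Y=X$, $\tau=c$ and $P_t=P(t)$ for $0\le t\le c$. All components of $\Gamma_t$ other than $D$ are orthogonal to $P_t$. For $t>0$, \eqref{canonical} gives
$$(K_X+\Gamma_t)\cdot P_t=(F-\tfrac12B)\cdot P(t)=f(t).$$
Now apply Proposition~\ref{formula}.
\end{proof}

\section{K-semistability}

In this section, $\FF$ is an arbitrary integral divisorial filtration for $(X,L)$, and we use the notation of \S\ref{nefpart}. We identify curves on $X$ with their strict transforms when we ask whether they lie in $\Gamma_t$. For $t<\tau$, put $\bar P_t=\pi_*P_t$, which is nef. Let $x(t)$ be the coefficient of $D$ in $N_t$, and let $Z_t$ be the part of $\pi_*N_t$ supported on curves not in $\TT$.

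Put $\Delta=D+\frac12(B+E)$. With $A$ denoting log discrepancies, define
$$h(t)=\sum_{C\subset\Gamma_t}A_X(C)\,(P_t\cdot C),\qquad g(t)=\sum_{C\subset\Gamma_t}A_{X,\Delta}(C)\,(P_t\cdot C).$$
Since $(X,D+B+E)$ is log canonical, we have
\begin{equation}\label{plt}
A_{X,\Delta}(C)\ge\tfrac12\left(A_X(C)-\ord_C(D)\right).
\end{equation}
The right hand side is positive unless $C=D$, as $D$ is smooth. In particular $g\ge0$.

An exceptional curve $C$ with $P_t\cdot C>0$ has $N_t\cdot C<0$, so it lies in $\Gamma_t$. Consequently
\begin{equation}\label{split}
(K_Y+\Gamma_t)\cdot P_t=K_X\cdot\bar P_t+h(t).
\end{equation}
For the same reason, if $G$ is an effective divisor supported on $\pi_*N_t$ and $(X,G)$ is log canonical, then
\begin{equation}\label{lcbound}
G\cdot\bar P_t=\sum_C\ord_C(G)\,(P_t\cdot C)\le h(t).
\end{equation}
Recall also that a nonzero effective $\RR$-divisor $G$ on $X$ has multiplicity at most $H_0\cdot G$ at every point. Hence $G/(H_0\cdot G)$ is log canonical.

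\subsection{The contribution of the tree}

We first compare the integrand of Proposition~\ref{formula} with $f(x(t))$. The comparison can fail only on the set
$$I=\{t<\tau : x(t)<3\}\cap\{t<\tau : Z_t\neq0\ \text{ or }\ \rho(t)\le\tfrac12\}.$$
By Lemma~\ref{zariski}, this is a bounded interval, possibly empty.

\begin{lemma}\label{local}
For every $t<\tau$, we have
$$(K_Y+\Gamma_t)\cdot P_t\ \ge\ f(x(t))+g(t)-18\cdot\mathbf 1_I(t).$$
\end{lemma}

\begin{proof}
We drop $t$ from the notation. By \eqref{canonical}, $K_X\equiv(F+\frac12E)-\Delta$. Expand $\Delta\cdot\bar P=\sum_C\ord_C(\Delta)(P\cdot C)$ over the curves of $Y$. The terms with $C\subset\Gamma$ add up to $h-g$. The other nonzero terms come from strict transforms of components of $\Delta$, and the degree of $P$ on a strict transform is at most the degree of $\bar P$ on its image. Hence \eqref{split} gives
\begin{equation}\label{terms}
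(K_Y+\Gamma)\cdot P\ \ge\ g+(F+\tfrac12E)\cdot\bar P-\sum_{C\subset X,\ C\not\subset\Gamma}\ord_C(\Delta)\,(\bar P\cdot C).
\end{equation}

If $C\not\subset\Gamma$, then $\bar P\cdot C\le L\cdot C-x\,(D\cdot C)$. So the four curves $B_i$ contribute at least $-2(6-x)_+$ to \eqref{terms}. The curve $D$ contributes nothing if $x>0$, and at least $-6$ if $x=0$. The contribution of the pair $E_j,F_j$ is
$$T_j=\begin{cases}F_j\cdot\bar P&\text{if }E_j\not\subset\Gamma,\\ (F_j+\frac12E_j)\cdot\bar P&\text{if }E_j\subset\Gamma.\end{cases}$$
It is always nonnegative. Since $\theta\le1$ and $f(0)=18-12-6$, it remains to show that $T_j\ge\theta(x)$ when $t\notin I$.

This is clear if $x\ge3$. Otherwise $Z=0$. Let $\alpha_j\ge0$ be the coefficient of $F_j$ in $N$. In the first case $T_j=1+\alpha_j$. In the second case, $F_j+\frac12E_j$ has degrees $\frac12$, $0$, $-\frac12$ on $D$, $E_j$, $F_j$, and so $T_j=\frac12(3-x+\alpha_j)$. In both cases $T_j\ge\theta(x)$.
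\end{proof}

\subsection{The contribution of the other curves}

The possible loss in Lemma~\ref{local} does not depend on $q$. We now show that on $I$, there is a gain of order $q$.

\begin{lemma}\label{global}
There is a constant $\kappa>0$, independent of $q$ and $\FF$, such that
$$h(t)\ge\kappa q\,\rho(t)^2-66\qquad\text{for all }t\in I.$$
\end{lemma}

\begin{proof}
Again we drop $t$. Suppose first that $\rho\le\frac12$. As $P$ is big, there is an effective $\RR$-divisor $G\equiv L$ with $\pi^*G\ge N$. So the coefficient of $N$ along any curve $C$ is at most $(H_0\cdot L)A_X(C)$. By the Hodge index theorem,
$$(H_0\cdot L)\,h\ \ge\ N\cdot P=\pi^*L\cdot P-P^2\ \ge\ L^2(\rho-\rho^2)\ \ge\ L^2\rho^2.$$
Since $H_0\cdot L\le q\,(H_0\cdot H)$ and $L^2\ge\frac12q^2H^2$, this case is done.

Now suppose that $Z\ne0$, and put $d=H_0\cdot Z$. Let $P'$ and $Z'$ be the orthogonal projections of $\bar P$ and $Z$ to $\TT^\perp\subset N^1(X)_\RR$. Projecting $L=\bar P+\pi_*N$ gives
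$$qH=P'+Z'.$$
We have $P'^2\ge\bar P^2\ge P^2>0$. Also $Z'=Z+W$, where $W$ is effective and supported on $\TT$. The coefficients of $W$ are fixed linear combinations of the numbers $Z\cdot C$ with $C\in\TT$. Hence they are at most $\gamma d$, for a constant $\gamma$ depending only on $X$ and $H_0$.

We estimate $y:=P'\cdot Z'=\bar P\cdot(Z+W)\ge0$ from both sides. The Hodge index theorem gives $P'^2Z'^2\le y^2$. Therefore
$$P'^2\,(qH\cdot Z)=P'^2(y+Z'^2)\le y\,(P'^2+y)=y\,(qH\cdot P')\le y\,q^2H^2.$$
As $H\cdot Z\ge d$ by \eqref{HH}, we get $y\ge\frac12qd\rho^2$.

On the other hand, \eqref{lcbound} gives $\bar P\cdot Z\le dh$. It also shows that the sum of $\bar P\cdot C$ over the curves $C\in\TT$ lying in $\Gamma$ is at most $h$. The other curves of $\TT$ satisfy $\bar P\cdot C\le L\cdot C$, and $\sum_{C\in\TT}L\cdot C=66$ by \eqref{degrees}. Thus $y\le dh+\gamma d(h+66)$. Comparing the two bounds, we obtain
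$$h\ge\frac{q\rho^2}{2(1+\gamma)}-66.\qedhere$$
\end{proof}

\begin{corollary}\label{absorb}
If $q$ is sufficiently large, then $\int_Ig\,dt\ge36\,|I|$ for every $\FF$, where $|I|$ is the length of $I$.
\end{corollary}

\begin{proof}
For $t\in I$ we have $D\cdot\bar P_t\le6+21x(t)\le69$. By \eqref{plt} and Lemma~\ref{global},
$$2g(t)\ge h(t)-D\cdot\bar P_t\ge\kappa q\,\rho(t)^2-135.$$
Assume that $I$ is nonempty, with left endpoint $t_*$. For $t<t_*$ we have $x(t)<3$ and $t\notin I$, so $\rho(t)>\frac12$. Hence $\rho(t_*)\ge\frac12$. Since $\rho$ is concave and nonnegative, $\int_I\rho^2\,dt\ge|I|/12$. So it suffices to take $\kappa q/12\ge135+72$.
\end{proof}

\subsection{Semistability and the case of equality}

We now fix $q$ for which Proposition~\ref{null} and Corollary~\ref{absorb} hold.

\begin{theorem}\label{semistable}
The polarized surface $(X,L)$ is K-semistable. If $\FF$ is an integral divisorial filtration with $\DF(\FF)=0$, then
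\begin{equation}\label{classification}
\FF^{kt}R_k=V_k\big(kx(t)\big)\qquad\text{for all }t\le\tau.
\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{standard}, it is enough to consider integral divisorial filtrations. Proposition~\ref{formula}, Lemma~\ref{local} and Corollary~\ref{absorb} give
\begin{equation}\label{lower}
\frac{L^2}{2}\DF(\FF)\ \ge\ \int_{-\infty}^\tau f(x(t))\,dt+\frac12\int_{-\infty}^\tau g(t)\,dt.
\end{equation}
The function $x(t)$ is convex and piecewise affine, and it vanishes for $t\ll0$. Let $\sigma_1<\cdots<\sigma_r$ be its positive slopes (possibly $r=0$), and let $x_i$ be its value at the right end of the piece of slope $\sigma_i$. With the convention $1/\sigma_{r+1}=0$, summation by parts and \eqref{Phi} give
$$\int_{-\infty}^\tau f(x(t))\,dt=\sum_{i=1}^r\Big(\frac1{\sigma_i}-\frac1{\sigma_{i+1}}\Big)\Phi(x_i)\ \ge\ 0.$$
Hence $\DF(\FF)\ge0$.

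Suppose that $\DF(\FF)=0$. As $g$ is nonnegative and piecewise affine, \eqref{lower} shows that $g(t)=0$ for all but finitely many $t<\tau$. For such $t$, \eqref{plt} implies that every component of $N_t$ other than the strict transform $\tilde D$ of $D$ is orthogonal to the nef and big divisor $P_t$. Thus
$$\pi^*L-x(t)\tilde D=P_t+\big(N_t-x(t)\tilde D\big)$$
is a Zariski decomposition. So every $s\in V_k(kx(t))$ satisfies $\pi^*\divi(s)\ge kN_t$. The converse is clear, and \eqref{sections} gives \eqref{classification} for these $t$. The remaining values follow, since both sides of \eqref{classification} are left continuous in $t$.
\end{proof}

\section{Existence of polystable degenerations fails}

We can now complete the proof of Theorem~\ref{intro1}. In the following statement the trivial test configuration is allowed.

\begin{theorem}\label{main}
Let $(X_0,L_0)$ be the central fibre of a test configuration for $(X,L)$. Assume that it is reduced and K-semistable. Then for every rational $c\in[6,7]$, the filtration $\GG_c$ induces a test configuration for $(X_0,L_0)$ with reduced central fibre and $\DF=0$. For all but finitely many $c$, its normalization is not a product. In particular, $(X_0,L_0)$ is not K-polystable.
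\end{theorem}

\begin{proof}
Let $\FF$ be the filtration of the given test configuration. The $\CC^*$-action on $X_0$ and its inverse define product configurations with invariants $\DF(\FF)$ and $-\DF(\FF)$. So $\DF(\FF)=0$. By Proposition~\ref{standard} and Theorem~\ref{semistable}, $\FF$ is given by \eqref{classification}. Write $\GG=\GG_c$. For fixed $k$, the subspaces $\FF^aR_k$ and $\GG^bR_k$ are then totally ordered by inclusion.

We first claim that the algebra
$$\mathcal R=\bigoplus_{k,a,b}\ \FF^aR_k\cap\GG^bR_k$$
is finitely generated. It is supported on the rational cone $\{k\ge0,\ a\le\tau k,\ b\le ck\}$. By Lemma~\ref{zariski}, this cone is a finite union of rational polyhedral cones on each of which $kx(a/k)-b$ does not change sign. On such a cone, the intersection is always $\FF^aR_k$ or always $\GG^bR_k$. So the corresponding subalgebra of $\mathcal R$ is obtained from the Rees algebra of $\FF$ or of $\GG$ by adjoining an invertible variable and restricting the degrees to a rational polyhedral cone. It is finitely generated by Gordan's lemma, and the claim follows.

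The Rees algebra of the filtration induced by $\GG$ on $\bigoplus\gr^a_\FF R_k$ is a quotient of $\mathcal R$. Hence this filtration defines a test configuration $\mathcal Y$ for $(X_0,L_0)$. Its graded pieces have the same dimensions as those of $\GG$ on $R_k$. By \eqref{defDF} and Proposition~\ref{null}, we get
$$\DF(\mathcal Y)=\DF(\GG_c)=0.$$

The central fibre of $\mathcal Y$ is
$$Y_0=\Proj S,\qquad S=\bigoplus_{k,a,b}\gr^b_\GG\gr^a_\FF R_k.$$
Since the two filtrations are nested, a section $s\in\FF^aR_k\cap\GG^bR_k$ has nonzero class in $S$ exactly when $s\notin\FF^{a+1}R_k$ and $s\notin\GG^{b+1}R_k$. Both filtrations are of the form \eqref{divisorial}, so this property passes to the powers of $s$. Thus $S$ has no homogeneous nilpotents, and $Y_0$ is reduced.

The summands with $b<ck$ form an ideal of $S$. In degree $k$, the quotient has dimension
$$\dim V_k(ck)=\tfrac12P(c)^2k^2+O(k),$$
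with $P(c)$ as in the proof of Proposition~\ref{null}. So $Y_0$ has a two-dimensional closed subscheme of degree $P(c)^2$. As $Y_0$ is reduced, $P(c)^2$ is the sum of the degrees of some of its irreducible components.

Suppose that the normalization of $\mathcal Y$ is a product. Since $Y_0$ is a reduced Cartier divisor, $\mathcal Y$ is regular at the generic points of $Y_0$. Hence the components of $Y_0$ have the same degrees as those of $X_0$. Then $P(c)^2$ belongs to a finite set depending only on $(X_0,L_0)$. But $P(c)^2$ has derivative $-2P(c)\cdot D<0$, so this happens for only finitely many $c$.
\end{proof}

Let us call a polarized variety a \emph{limit} of $(X,L)$ if it is the special fibre of a flat polarized family over a smooth curve whose other fibres are isomorphic to $(X,L)$, or more generally if it is reached by finitely many such steps.

\begin{corollary}\label{reductive}
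No limit $(X_0,L_0)$ of $(X,L)$ with $\Aut(X_0,L_0)$ reductive is K-polystable.
\end{corollary}

\begin{proof}
Embed all the varieties involved by a sufficiently divisible multiple of their polarizations. The Hilbert point of $X_0$ lies in the closure of the orbit of that of $X$, and its stabilizer is reductive. In this situation it is the limit of a point of that orbit under a one-parameter subgroup \cite[Proposition 1]{D12}. So $(X_0,L_0)$ is the central fibre of a test configuration, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}
The points in the construction of $X$ were subject only to the open conditions stated there. So the examples come in positive-dimensional families.
\end{remark}

Our argument does not treat limits which have non-reductive automorphism group and are not central fibres of test configurations. This leaves the following

\begin{question}
Does Corollary~\ref{reductive} hold without the assumption on the automorphism group?
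\end{question}

\end{document}
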